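**Géométrie algébrique / *Algebraic Geometry***

Claude

*Autonomous unpublished manuscript*

# Derived equivalence of mirror integrable systems

**Abstract.** We extend Fourier–Mukai duality over the whole base of an algebraic integrable system. The only hypothesis on the singular fibres is that the general one is irreducible and nodal. The others may be reducible or non-reduced, the polarization is arbitrary, and the total space may be compact. We show that a mirror partner exists, and that it carries a twisted noncommutative crepant resolution with the same derived category as the given system. If the partner is smooth, the Poincaré bundle extends to a Cohen–Macaulay kernel of an equivalence. The proof constructs fractional powers of the polarization by quantizing in characteristic p.

***Équivalence dérivée de systèmes intégrables miroirs***

**Résumé.** *Nous prolongeons la dualité de Fourier–Mukai au-dessus de toute la base d'un système intégrable algébrique dont la fibre singulière générale est irréductible et nodale.*

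### Version française abrégée

Soit $X\to B$ une fibration lagrangienne projective entre variétés lisses, à fibres irréductibles et nodales en codimension un. Nous montrons que la fibration abélienne duale admet un modèle minimal $Y\to B$, muni d'un faisceau d'algèbres $\Lambda$ tel que $D^b(Y,\Lambda)\simeq D^b(X)$. Ce faisceau est de Cohen–Macaulay, de dimension globale finie, et d'Azumaya sur le lieu lisse. Le point essentiel est que certains fibrés semi-homogènes de la fibre générique se prolongent en fibrés vectoriels sur $X$ et vérifient un théorème d'annulation. On les obtient par quantification en caractéristique $p$, puis par relèvement.

---

The aim of this note is to continue the duality of tori that defines mirror symmetry for an integrable system across the singular fibres. Hausel and Thaddeus [14] showed that the Hitchin systems for SL and PGL have dual smooth fibres. They conjectured that the total spaces have equal stringy Hodge numbers, and this was proved in [12]. Behind it lies a stronger expectation: any integrable system should have a dual, and Mukai's equivalence [23] between the smooth fibres should extend over the whole base [2, 10]. Both assertions are open in general [4, 20, 26]. We prove them under one hypothesis, which concerns only codimension one in the base. Singular duals are resolved noncommutatively.

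An *integrable system* is a projective surjective morphism $\pi:X\to B$ of smooth quasi-projective complex varieties, with connected fibres, where $X$ has dimension $2n$ and carries a closed algebraic symplectic form $\omega$ for which the general fibre is Lagrangian.

Call a fibre *nodal* if it is obtained from a bundle $\mathbf P(\mathcal O\oplus \mathcal N)$ over an abelian $(n-1)$-fold $\Sigma$, with $\mathcal N\in{\rm Pic}^0\Sigma$, by gluing the two sections along a translation. Our hypothesis is:

**(N)** *Over an open set $B_1\subset B$ whose complement has codimension at least two, every fibre is smooth or nodal.*

Let $L$ be relatively ample, and let $c\in\mathbf Q$ be such that $cL$ is an integral class on the smooth fibres. A *mirror partner* of $X$ is a normal variety $Y$, projective and equidimensional over $B$, such that:

- $Y$ has canonical singularities, and $K_Y$ is trivial locally over $B$;
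- its generic fibre is the component ${\rm Pic}^{cL}$ of the Picard scheme of the generic fibre of $X$;
- some relatively ample $H$ on $Y$ is generically proportional to the polarization dual to $L$.

THEOREM 1. – *Let $X\to B$ be an integrable system satisfying* (N).

(1) *A mirror partner exists for every $L$ and $c$.*

(2) *Every mirror partner $Y$ carries a coherent sheaf of algebras $\Lambda$, maximal Cohen–Macaulay, of finite global dimension and Azumaya on the smooth locus, with a $B$-linear equivalence*
$$D^b(Y,\Lambda)\simeq D^b(X).$$
*Its kernel is a maximal Cohen–Macaulay sheaf on $X\times_BY$. On the smooth fibres it is Mukai's equivalence.*

(3) *If $Y$ is smooth, the Poincaré bundle extends to a twisted Cohen–Macaulay sheaf, flat over both factors, which gives $D^b(Y,\beta)\simeq D^b(X)$ for a Brauer class $\beta$. If $Y=\tilde Y/\Gamma$, with $\tilde Y$ smooth and $\Gamma$ finite abelian acting freely in codimension one, then $D^b([\tilde Y/\Gamma],\beta)\simeq D^b(X)$ for a Brauer class $\beta$ on the orbifold.*

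Here are three cases.

- Let $X=M^d_{\rm Dol}$ be the ${\rm SL}(r)$ Hitchin system of a curve of genus $g\ge2$, with $d$ prime to $r$ and $(g,r)\ne(2,2)$. The general singular spectral curve has one node, and (N) holds. By the Proposition of [14], every ${\rm PGL}(r)$ space $\hat M^e_{\rm Dol}$ is a mirror partner. This includes $\hat M^0_{\rm Dol}$, whose singularities were an obstacle in [14].
- Let $X\to\mathbf P^5$ be a smooth symplectic compactification of the intermediate Jacobian fibration of any smooth cubic fourfold. Then (N) holds [17], and $X$ is its own mirror partner. The zero section forces $\beta=0$, so the Poincaré sheaf gives an autoequivalence of $D^b(X)$.
- Hypothesis (N) holds for the smooth Beauville–Mukai systems of very ample curve classes on K3 surfaces, primitive or not.

Earlier equivalences over singular fibres use special descriptions of those fibres. They cover compactified Jacobians of integral or reduced planar curves [1, 21, 25], Prym varieties of integral curves (see [29]), and Hilbert schemes of elliptic surfaces (see [4]). For Hitchin systems, Toda [27] treats open sets of reduced spectral curves. For general systems with integral fibres, Arinkin and Fedorov [2] give a partial transform. Dual fibrations were compactified by Kim [16] and Saccà [24], and our proof of (1) follows Saccà's method. The substance of the theorem is (2) and (3).

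Noncommutative duals are predicted for Hitchin and Beauville–Mukai systems by Pădurariu and Toda (see [28]). We do not compare $\Lambda$ with their quasi-BPS categories. Nor do we treat systems with reducible or cuspidal fibres in codimension one.

The idea of quantizing in characteristic $p$ and lifting the resulting bundles is due to Bezrukavnikov and Kaledin [5, 15]. Their quantizations require $\omega$ to be locally exact modulo $p$, which usually fails for compact $X$. We shall need exactness only to second order along the fibres.

&nbsp;

We begin with some standard facts. A subscript $1$ denotes restriction over $B_1$, and $j$ is the corresponding open immersion. We shrink $B_1$ in codimension two when convenient. "Maximal Cohen–Macaulay" is abbreviated MCM. A complex is *free in degree $i$* if it is quasi-isomorphic to a free module placed in that degree.

**(A)** The map $\pi$ is flat, and $\omega$ vanishes on every smooth variety mapping to a fibre [18]. Moreover $R^i\pi_*\mathcal O=\bigwedge^iR^1\pi_*\mathcal O\cong\Omega^i_B$ [19, 26]. Contracting Hamiltonian vector fields with $c_1(\ell)$, for a line bundle $\ell$, gives $\kappa_\ell:\Omega^1_B\to R^1\pi_*\mathcal O$. The map $\kappa_L$ is an isomorphism, since over $B_1$ it is the differential of an isogeny.

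**(B)** Let $C$ be a bounded coherent complex on a projective scheme over a local ring. If $R\Gamma(C(m))$ is free in degree $0$ for $m\gg0$, then $C$ is a flat sheaf. A coherent sheaf flat over $B$ equals $j_*$ of its restriction.

**(C)** Let $f$ be a flat projective morphism of Gorenstein schemes, of relative dimension $n$, and let $C$ be MCM. Then $Rf_*C(m)$ is a shifted MCM sheaf for $|m|\gg0$. Indeed, for $m\gg0$ it is a sheaf, so its derived dual lies in degrees $\ge0$. That dual is $Rf_*(C^\vee\otimes\omega_f(-m))[n]$, which lies in degrees $\le0$.

**(D)** Let $V,V'$ be nonzero reflexive modules over a regular local $\mathbf C$-algebra. If $(V\otimes V')^{\vee\vee}$ is free, so is $V$. Indeed ${\rm End}\,V$ is a summand of a free module, and [3] applies.

A nodal fibre $Z$ is acted on by its smooth locus $G$, a semiabelian variety. Also $G^\vee={\rm Pic}^0Z$ is an extension of $\Sigma^\vee$ by $\mathbf G_m$, and its nontrivial elements are acyclic. Collapsing the vanishing cycles identifies $H^*(Z,\mathbf Z)$ with the monodromy invariants in the cohomology of a nearby smooth fibre.

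Call a sheaf on $Z$ *invariant* if it is isomorphic to all its $G$-translates. Call a sheaf on a smooth or nodal fibre *balanced* if it is Gieseker semistable with the reduced Hilbert polynomial of $\mathcal O$.

LEMMA 1. – *Let $V$ be an invariant sheaf on a nodal fibre, in any characteristic. Then $V\otimes N$ is acyclic for $N$ outside finitely many fibres of $G^\vee\to\Sigma^\vee$. If $V$ is torsion-free and $V\otimes N$ is acyclic for all but finitely many $N$, then $V$ is balanced.*

*Proof.* – Let $\nu$ be the normalization, $\rho$ its ruling, and $\Sigma_0$ one of the two sections. Translation-invariant sheaves on $\Sigma$ are iterated extensions of elements of $\Sigma^\vee$ [22]. Apply this to the kernel and cokernel of $V\to\nu_*\nu^*V$, filtered by powers of the ideal of $\Sigma$, and to the components of $\nu^*V$ in the semiorthogonal decomposition of the ruling. We find that $V$ lies in the triangulated category generated by the sheaves
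$$\nu_*(\rho^*M(-\Sigma_0))\quad\text{and}\quad M\ \text{(supported on }\Sigma),\qquad M\in\Sigma^\vee .$$

Let $\hat V$ be the perfect complex $N\mapsto R\Gamma(V\otimes N)$ on $G^\vee$. Generators of the first kind have $\hat V=0$ and the Hilbert polynomial $P_Z$ of $\mathcal O_Z$. For the second kind, $\hat V$ is a line bundle on one fibre of $G^\vee\to\Sigma^\vee$, in degree $n-1$. This proves the first claim.

At the generic point of such a fibre, $\hat V$ has cohomology only in degrees $n-1$ and $n$, by the acyclicity lemma. The Hilbert polynomial of $V$ is ${\rm rk}(V)P_Z+a(V)P_\Sigma$, where $a(V)$ is the sum over these generic points of ${\rm length}\,H^{n-1}-{\rm length}\,H^n$. Under the second hypothesis $\hat V$ vanishes at all of them, so $a(V)=0$. A maximal destabilizing subsheaf $V'$ would be invariant, with invariant quotient, and would have $a(V')>0$. But $H^{n-1}(\hat V')$ injects into $H^{n-1}(\hat V)=0$. ∎

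LEMMA 2. – *The variety ${\rm Pic}^{cL}$ has a smooth model $Y_1\to B_1$ with smooth or nodal fibres, and every mirror partner restricts to it. The Poincaré bundle extends to a twisted MCM sheaf $P$, flat over both factors, which gives an equivalence $\Phi:D^b(Y_1,\beta)\to D^b(X_1)$. This equivalence intertwines the actions of $G\times G^\vee$ by translations and tensor products.*

*Proof.* – Work over the completed strict henselization at a generic point of the discriminant. There $X$ has a section. The class $cL$ lifts to $H^2(Z,\mathbf Z)$, and it comes from a line bundle because $R^2\pi_*\mathcal O$ is torsion-free. So we may take $c=0$.

Now $X$ is Mumford's model [11, Ch. III] of an abelian variety with torus rank one and period of valuation one. The dual has the same properties. Let $Y_1$ be its Mumford model. The smooth loci are the Néron models $G$ and $G^\vee$. Since $Y_1$ is a regular minimal model with irreducible closed fibre, a mirror partner agrees with it in codimension one. The two are then equal, as $H$ is ample on both.

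Let $P$ be the reflexive extension of the Poincaré bundle. It is unique, so the equivariance extends from the generic fibre. The product $X_1\times_BY_1$ is singular only along the product of the two nodal loci, where its equation is $xy=x'y'$. On Mumford's uniformizations, $P$ is the Poincaré bundle of the abelian parts, twisted by the divisor with multiplicity $\pm ii'$ on the component $(i,i')$. So locally $P$ is the ideal $(x,x')$ or $(x,y')$. It is MCM, hence flat over both regular factors.

For the equivalence we argue as in [25]. The complex $Q$ on $Y_1\times Y_1$ with fibres $R{\rm Hom}_X(P_y,P_{y'})[2n]$ has amplitude $[-2n,0]$. Two line bundles $P_y,P_{y'}$ contribute only if $y=y'$. For fixed $y$, only finitely many $y'$ in the nodal locus contribute, by Lemma 1 applied to the local Ext sheaves. The same holds with $y,y'$ exchanged. So off the diagonal, the support of $Q$ has dimension less than $2n$.

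By the acyclicity lemma, $Q$ is a Cohen–Macaulay sheaf of pure dimension $2n$. It is therefore a line bundle on the diagonal. The composite in the other order is treated symmetrically. ∎

*Proof of Theorem 1(1).* – Over the generic point, both $X$ and ${\rm Pic}^{cL}$ have isogenies to ${\rm Pic}^0$. They are multiples of $x\mapsto\phi_L(x-o)$ and $y\mapsto y-cL$, where $o$ is a centre of symmetry of $L$. Over $B_1$ they are étale on the smooth loci. Translation by a section changes $\omega$ by a form from the base, additively in the section, so torsion sections preserve $\omega$. Thus $\omega$ induces a symplectic form $\omega_Y$ on $Y_1$. By trace and pullback, it is regular on any smooth model projective over $B$.

The generic fibre is abelian, so such a model has a good minimal model over $B$ [13, Thm. 2.12]. There the divisor of $\omega_Y^n$ is effective, relatively semiample, and supported over $B\setminus B_1$. It is therefore zero. By [6], the big divisor $H$ has a relatively ample model $Y$. This is a symplectic variety, so its Lagrangian fibration is equidimensional [9, Prop. 114]. ∎

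We next normalize $L$. On the generic fibre, $H$ is symmetric about a point which is unique up to torsion. That point defines a class $\mu\in{\rm Pic}(X/B)_{\mathbf Q}$. Tensoring $P$ by $L^{-k}$ replaces $\mu$ by $\mu-kL$, so we may assume $-\mu$ is relatively ample. Replace $L$ by a multiple of $-\mu$. Then $\mu=cL$, for the new value of $c$.

After passing to a power of $H$, the autoequivalence
$$\Psi=\Phi\circ(H\otimes-)\circ\Phi^{-1}$$
of $D^b(X_1)$ commutes, on the geometric generic fibre, with an inversion preserving $L$.

LEMMA 3. – *The group $G^\vee={\rm Pic}^0_{X/B}$ is a smooth quasi-projective scheme over all of $B$. It has a relatively ample bundle $H_0$ which is generically symmetric and proportional to the dual polarization. There are $e_0>0$ and a homomorphism $f:G^\vee\to{\rm Aut}(X/B)$ with $f(N)^*L=L\otimes N^{e_0}$.*

*Proof.* – By (A) and Artin's representability theorem, $G^\vee$ is a smooth algebraic space, analytically equal to $R^1\pi_*\mathcal O/R^1\pi_*\mathbf Z$. Choose $e_0$ so that $e_0\phi_L^{-1}$ is an isogeny on the smooth fibres. Let $f(\exp v)$ be the time-one flow of $e_0\kappa_L^{-1}(v)$. Local sections of $R^1\pi_*\mathbf Z$ act trivially on the smooth fibres, hence everywhere, so $f$ is well defined. It is holomorphic and generically algebraic, hence algebraic.

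The kernel of $f$ is closed and lies in the étale group $G^\vee[e_0]$. The zero section is closed in that group, because by (N) a line bundle trivial on the generic fibre comes from the base. So $G^\vee$ is separated and $f$ is quasi-finite, hence quasi-affine. Let $H_0$ be the pullback of the polarization $t\mapsto\det R\Gamma(L^a\otimes t^*L^a)$, $a\gg0$, of the Hilbert scheme of graphs. It is symmetric, and Riemann–Roch gives its class. ∎

&nbsp;

Now fix $b\in B$. Put $R=\hat{\mathcal O}_{B,b}$, with fraction field $K$, and let $Z$ be the fibre over $b$, about which nothing is assumed. Line bundles on $X_K$ extend uniquely to $X_R$. Those numerically trivial on $Z$ are generated by the divisible group $G^\vee(R)$ and a finite group $\Theta$.

Let $s=u/r$ be in lowest terms, with $r>0$ prime to the Euler characteristic $\chi$ of $L$ on a fibre. On the geometric generic fibre there are simple semihomogeneous bundles of slope $c_1/{\rm rk}=sL$. They have rank $r^n$ and form one orbit under ${\rm Pic}^0$, with stabilizer the $r$-torsion [22].

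A *fractional power of slope $s$* is a reflexive sheaf $V$ on $X_R$ such that:

1. on the geometric generic fibre, $V$ is such a bundle;
2. along each geometric fibre over a height one prime, $V$ is locally free and ${\mathcal End}\,V$ is balanced;
3. $\det V$ is numerically equivalent to $L^{ur^{n-1}}$ on $Z$.

LEMMA 4. – *Let $V,V'$ satisfy conditions 1 and 2, with slopes $s=u/r$ and $s'=u'/r'$.*

(a) *If $s=s'$, there is a line bundle $x$ on $X_R$, generically of degree zero, with $\det V'=\det V\otimes x^{r^{n-1}}$, such that $V'\cong V\otimes N$ whenever $x=N^r$.*

(b) *If $s\ne s'$, then $R{\rm Hom}(V,V'\otimes N)$ is independent of $N\in G^\vee(R)$.*

*Proof.* – First, $V$ is Gieseker stable on the fibres in condition 2. There ${\rm ch}\,V=r^ne^{sL}$, since their cohomology injects into that of the generic fibre. Let $F$ be a subsheaf of rank $\varrho$. The inclusion $F\otimes V^\vee\subset{\mathcal End}\,V$ gives $P_F(m)\le\varrho\chi(m+s)^n$ for $m\gg0$. Equality would make $\varrho\chi u^n/r^n$ an integer, so that $\varrho=r^n$.

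A nonzero map between stable sheaves with equal Hilbert polynomials is an isomorphism. Hence $V$ is determined by its generic fibre over each height one prime, and then everywhere by reflexivity.

For (a), write $V'=V\otimes N_1$ on the geometric generic fibre. Then $x=N_1^r$ is a $K$-point of the Picard scheme. It extends over the height one primes by the Néron property. The obstruction to representing it by a line bundle is thus an unramified Brauer class, and it vanishes because $R$ is regular and strictly henselian. The assertions follow.

For (b), let $t=f(N_1)^{rr'}$ with $N_1\in G^\vee(R)$. By (a), $t^*V\cong V\otimes N_1^{e_0ur'}$ and $t^*V'\cong V'\otimes N_1^{e_0u'r}$. Now use the divisibility of $G^\vee(R)$. ∎

The main step is the following. Its proof occupies the last part of the note.

THEOREM 2. – *There is an integer $i_0$ such that, for all large primes $p$, every fractional power with denominator $p$ is locally free on $X_R$. If $V,V'$ are fractional powers of slopes $u/p$ and $u'/p$, with $p\nmid uu'$ and $u'-u\ge i_0$, then $R{\rm Hom}(V,V')$ is free in degree $0$.*

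We first remove the restriction that the two denominators be the same prime.

Let $\Phi_0$ and $\Psi_0$ be the functors $\Phi$ and $\Psi$ for $c=0$ and the polarization $H_0$. They involve only $B_1$. On slopes, $\Psi_0$ sends $1/s$ to $1/s-w$, and $\Psi$ sends $1/(s-c)$ to $1/(s-c)-e$, for some $w,e>0$ [23].

Passing to a power of $H_0$, assume that $w>1$ is an integer divisible by $\chi$, and that some section of $H_0$ has an affine nonvanishing locus $G_\circ\subset G^\vee_R$ meeting the closed fibre. Passing to a power of $H$, assume that $\Psi$ acts on vectors $(u,r)$ by a matrix in ${\rm SL}(2,\mathbf Z)$ congruent to the identity modulo $w$.

Let $\ell=L^k\otimes\theta$, with $\theta$ torsion, and put $g=\Psi^a\circ(\ell\otimes-)$. Take first $k\ll0$ and then $|a|\gg0$. By (C):

- $T_\ell=\Phi^{-1}(\ell)$ is a twisted vector bundle;
- $g(\mathcal O)$ is a shifted vector bundle;
- $g\Phi_0$ has a shifted MCM kernel.

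The bound on $k$ can be chosen over all of $B_1$, so it is independent of $b$. It is independent of $\theta$ by equivariance. Let $M(\ell,a)$ be $j_*$ of the bundle underlying $g(\mathcal O)=\Psi^a(\ell)$.

THEOREM 3. – *The sheaves $M(\ell,a)$ are locally free on $X_R$. If $M$ and $M'$ are two of them, and $M$ has the smaller slope, then $R{\rm Hom}(M,M')$ is free in degree $0$ and $R{\rm Hom}(M',M)$ is free in degree $n$.*

*Proof.* – Let $g'$ be any word in $\Psi$, $\Psi_0$, and tensor products with powers of $L$ and torsion bundles. Suppose $g'(\mathcal O)$ is a shift of a vector bundle $V$. We claim that $j_*V$ is a fractional power.

Its denominator is $\pm1$ modulo $w$, which gives condition 1. Symmetry under the inversion makes $\det V$ proportional to $L$ in ${\rm Pic}(X_K)_{\mathbf Q}$, which gives condition 3.

By Lemma 2, $(t,N)\in G\times G^\vee$ sends $g'(\mathcal O)$ to $g'(\psi(t,N))$, for a homomorphism $\psi:G\times G^\vee\to G^\vee$. As $V$ has nonzero rank, $\psi|_{G^\vee}$ is an isogeny generically, and so also on the semiabelian fibres. Thus on a nodal fibre ${\mathcal End}\,V$ is invariant, and $R\Gamma({\mathcal End}\,V\otimes N)=R\Gamma(\psi(0,N))$ vanishes for all but finitely many $N$. Lemma 1 gives condition 2 there. On smooth fibres ${\mathcal End}\,V$ is homogeneous, hence balanced.

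Write $M,M'$ in terms of $g,g'$ as above, and let $(g_1,g_2)$ and $(g'_1,g'_2)$ be the bottom rows of their matrices. Both are congruent to $(0,1)$ modulo $w$. For $|q|\gg0$ and then $|m|\gg0$, the object $g\Psi_0^m(L^q)$ is a shifted vector bundle, by (C). It gives a fractional power $E_m$ with denominator
$$|g_2+g_1q-mwqg_2|.$$
Its slope tends to that of $M$ as $|m|\to\infty$. Define $E'_{m'}$ from $g'$ and $q'$ in the same way.

Choose $|q|,|q'|$ to be distinct large primes with
$$qg_2>0,\qquad q'g'_2<0,\qquad g_1q\equiv1\pmod{g_2},\qquad g'_1q'\equiv1\pmod{g'_2}.$$
By Dirichlet's theorem, infinitely many primes $p$ satisfy
$$p\equiv1\pmod{wg_2g'_2},\qquad p\equiv g_2\pmod q,\qquad p\equiv g'_2\pmod{q'}.$$
Each is the denominator of both $E_m$ and $E'_{m'}$ for some $m,m'$, and $m\to-\infty$, $m'\to+\infty$ as $p$ grows. By Theorem 2, far enough along this sequence both sheaves are locally free and $R{\rm Hom}(E_m,E'_{m'})$ is free in degree $0$.

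Tensor the kernel of $g'\Phi_0$ with $\Phi_0^{-1}(L^{q'})$, and remove the shift. Restrict the result to $G^\vee\times_BX_1$, which discards only a set of codimension two. Let $\mathcal T'$ be its reflexive extension to $G^\vee\times_BX_R$. Then $\mathcal T'\otimes H_0^{m'}$ has direct image $E'_{m'}$ on $X_R$. Define $\mathcal T$ in the same way from the dual of the kernel for $g$ and $q$, so that $\mathcal T\otimes H_0^{-m}$ has direct image $E_m^\vee$.

The direct images of $\mathcal T$ and $\mathcal T'$ from $G_\circ\times_RX_R$ are filtered colimits of the $E_m^\vee$ and the $E'_{m'}$, and we may take these colimits along our sequence. So $\mathcal T$ and $\mathcal T'$ are flat over $X_R$ there. For the same reason, the derived direct image $Q$ of $\mathcal T\otimes_{\mathcal O_X}\mathcal T'$ on $G_\circ\times_RG_\circ$ is a coherent sheaf flat over $R$.

Fix a closed point $x\in Z$. Take sections $N,N'$ of $G_\circ$ through a general pair of points of the closed fibre. By generic flatness and the fibrewise criterion:

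- $\mathcal T$ and $\mathcal T'$ are flat over $G_\circ$ along these sections;
- they are locally free at the points above $x$;
- $Q$ is locally free along $(N,N')$.

By (B), $\mathcal T'|_{N'}$ is the reflexive product of $j_*g'(N')$ with a nonzero reflexive $R$-module. By (D), both factors are free at $x$. By Lemma 4(a), $j_*g'(N')$ is a twist of $M'$ by an element of $G^\vee(R)$: the line bundle in that lemma depends homomorphically on $N'$, so it is divisible. The same holds for $M$.

Thus $M$ and $M'$ are locally free. Restricting $Q$ to $(N,N')$ and using Lemma 4(b), we see that $R{\rm Hom}(M,M')$ is free in degree $0$. The last claim is Serre duality. ∎

*Proof of Theorem 1(2) and (3).* – Put
$$\mathcal K_\ell=j_*(P\otimes T_\ell),\qquad \Lambda(\ell',\ell)=j_*{\mathcal Hom}(T_{\ell'},T_\ell).$$
These are untwisted coherent sheaves on $X\times_BY$ and on $Y$. We work over $R$.

For $a\gg0$ we have $Rp_{X*}(\mathcal K_\ell\otimes H^a)=M(\ell,a)$. So $\mathcal K_\ell$ is flat over $X$. Let $C=Rp_{Y*}(\mathcal K_\ell\otimes M(\ell',a)^\vee)$. For $m\gg0$,
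$$R\Gamma(C\otimes H^m)=R{\rm Hom}(M(\ell',a),M(\ell,m))$$
is free in degree $0$. By (B) and Lemma 2, $C=\Lambda(\ell',\ell)\otimes H^{-a}$. Hence, for every $d\in\mathbf Z$ and $a\gg0$,
$$R\Gamma(Y,\Lambda(\ell',\ell)\otimes H^d)=R{\rm Hom}(M(\ell',a),M(\ell,a+d)).\tag{1}$$

The slope of $M(L^k\otimes\theta,a)$ is $c-\big(ea+\frac1{c-k}\big)^{-1}$. By Theorem 3, the complex (1) is therefore free in degree $0$ if $d>0$, or if $d=0$ and $k'<k$. It is free in degree $n$ if $d<0$. It follows that $\Lambda(\ell',\ell)$ is flat over $R$ with Cohen–Macaulay fibres, so it is MCM.

For $i\gg0$ we have $Rp_{Y*}(\mathcal K_\ell\otimes L^i)=\Lambda(L^{-i},\ell)$. So (1) also computes the cohomology of $Rp_{X*}(\mathcal K_\ell\otimes H^d)\otimes L^i$. By (B),
$$Rp_{X*}\mathcal K_\ell=\ell,\qquad Rp_{X*}(\mathcal K_\ell\otimes H^d)=M(\ell,d)[-n]\quad(d\ll0).\tag{2}$$
The second formula shows that the fibres of $\mathcal K_\ell$ over $X$ are Cohen–Macaulay. So $\mathcal K_\ell$ is MCM.

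Over all of $B$, choose finitely many $k\ll0$ such that the $L^k$ generate $D^b(X)$ locally over $B$. Put $T=\bigoplus T_{L^k}$, $\Lambda=j_*{\mathcal End}\,T$ and $\mathcal K=\bigoplus\mathcal K_{L^k}$. Define
$$\Xi(\mathcal M)=Rp_{X*}(\mathcal M\otimes^{L}_\Lambda\mathcal K).$$
Whether $\Xi$ is an equivalence can be checked over each $R$.

For $m>a\gg0$, consider the map induced by $\Xi$ on $R{\rm Hom}(\Lambda\otimes H^a,\Lambda\otimes H^m)$. Its source and target are free in degree $0$, and it is an isomorphism over $B_1$. So it is an isomorphism. Every tail of the sequence $\Lambda\otimes H^m$ generates the perfect complexes, so $\Xi$ is fully faithful on them. By (2), its image contains a generator.

Thus $\Xi$ is an equivalence on perfect complexes, and hence on the quasi-coherent derived categories. On both sides, the bounded coherent complexes are those whose total Ext from each perfect complex is finite over $R$. Since $X$ is smooth, every bounded coherent complex of $\Lambda$-modules is therefore perfect. On the smooth locus of $Y$, the algebra $\Lambda$ is locally free and Azumaya in codimension one, hence Azumaya. This proves (2) and the first part of (3).

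Finally let $Y=\tilde Y/\Gamma$. By purity the cover is étale over $Y_1$, so the characters of $\Gamma$ give torsion line bundles on $Y_1$. By Lemma 2, twisting $T_\ell$ by one of them gives $T_{\ell\otimes\theta}$ over $R$, with $\theta$ torsion. We may therefore add all these twists to $T$ in the argument above. Then $\Lambda$ becomes $\tilde\Lambda\rtimes\Gamma$, where $\tilde\Lambda$ is the reflexive extension to $\tilde Y$ of the original ${\mathcal End}\,T$. This extension is MCM, hence Azumaya. ∎

&nbsp;

It remains to prove Theorem 2. Replace $B$ by an affine étale neighbourhood of $b$, with étale coordinates $t_1,\dots,t_n$ whose only common zero is $b$. Let $\xi_a$ be the Hamiltonian field of $t_a$.

Consider the line bundles $\ell$ on $X_R$ whose generic class is an integer multiple $\lambda(\ell)L$. By Artin approximation, we may assume that $\Theta$ is defined on $X$, and that a finitely generated group $\Pi\ni L$ of line bundles on $X$ represents all numerical classes of such $\ell$.

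Adjoin variables $\tau_a$ with $d\tau_a=dt_a$, and let $I=(\tau)$. This describes the formal neighbourhood of the graph of $\pi$. The differential is linear over $\mathcal O_B$ acting by $\varphi\mapsto\varphi(t-\tau)$.

LEMMA 5. – *On some affine cover $\{U_i\}$ of $X$ there are $\eta_i\in\Omega^1(U_i)[\tau]$ such that, modulo $I^2$, we have $d\eta_i=\omega$ and the differences $\eta_i-\eta_{i'}$ are exact.*

*Proof.* – Consider the complex with terms $\Omega_X^q[\tau]/I^{4-q}$. It has a finite filtration whose graded complexes are $\mathcal O_X$-linear. So its direct images are coherent on $B$ and commute with analytification.

By (A), $\omega$ vanishes on a smooth proper hypercover of any fibre. Its class therefore vanishes in the cohomology of that fibre, and so over a small ball. Hence its class in the second direct image of our complex is zero. As $B$ is affine, $\omega$ is a Čech–de Rham coboundary in this complex. ∎

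Spread out all these data over a smooth $\mathbf Z$-subalgebra $O\subset\mathbf C$. By Serre vanishing, choose $i_0$ so that $L^i\otimes\theta$ has no higher cohomology on any fibre, for $i\ge i_0$ and $\theta\in\Theta$.

For large $p$, choose a point of $O$ over $\bar{\mathbf F}_p$ and lift it to an injection of $O$ into the Witt vectors. Conditions (N) and the statements about $R^i\pi_*\mathcal O$ and $\kappa_L$ persist modulo $p$, as does $\kappa_\ell=\lambda(\ell)\kappa_L$. We now work in characteristic $p$, and $\ell$ ranges over elements of $\Pi$ with $p\nmid\lambda(\ell)$.

Let $F:X\to X'=X\times_{B,{\rm Frob}}B$ be the relative Frobenius. The scheme $X'$ is an integral local complete intersection, and we identify its topological space with that of $X$. Put $\mathcal D_\ell={\mathcal End}_{X'}(F_*\ell)$.

The critical locus of $\pi$ has codimension at least two. Away from it the $\xi_a$ form a basis of the vertical vector fields. By Hartogs, $\xi^p=C\xi$ for a matrix $C$ of functions on $B$; powers of vectors are taken componentwise. By Hartogs again, $\mathcal D_{\mathcal O}$ is free over $\mathcal O_X$ on the monomials in $\xi$ with exponents less than $p$. In particular ${\mathcal Hom}(F_*\ell,F_*\ell')$ is an iterated extension of copies of $F_*(\ell'\ell^{-1})$.

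LEMMA 6. – *The module $H^i(\mathcal D_\ell)$ is free of rank $\binom ni$ over $\mathcal O_B$, and $H^2(\mathcal O_{X'})\to H^2(\mathcal D_\ell)$ is zero. Over $B_1$, the sheaf $F_*\ell$ is locally projective over $\mathcal D_\ell$, and $\mathcal D_\ell$ is balanced on each fibre.*

*Proof.* – Filter by order in $\xi$. The first differential sends $\xi_a$ to $\pm\kappa_\ell(dt_a)$. By (A), the first page is therefore the de Rham complex of $\mathcal O_B[\xi]/(\xi^p)$. Its cohomology is exterior on the classes $\xi_a^{p-1}d\xi_a$. Later differentials raise the degree and lower the order, so they vanish. This proves the first sentence.

Over $B_1$, the inclusion $\mathcal O_{X'}\subset\mathcal O_X$ splits locally. At a node, up to smooth factors, it is the inclusion of the monomials $x^iy^{i'}$ with $i\equiv i'$ modulo $p$. This gives projectivity.

On a nodal fibre, $F_*\mathcal O$ is invariant, and $F^*$ is an isogeny on ${\rm Pic}^0$. So $F_*\mathcal O$ is balanced by Lemma 1. On a smooth fibre it is homogeneous. ∎

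LEMMA 7. – *Let $A$ be an abelian scheme of relative dimension $n$ over an Artin local ring of residue characteristic $p$, with a line bundle $\ell$ such that $p\nmid\chi(\ell)$. Let $E_0$ be a simple bundle of slope $\ell/p$ on the closed fibre, with $h^1({\mathcal End}\,E_0)=n$. Then deformations of $E_0$ are unobstructed. Any two differ by an element of ${\rm Pic}^0$ after a faithfully flat base change.*

*Proof.* – We may make flat local base changes. Then $\ell$ descends to a line bundle $\vartheta$ with $\chi=\pm1$, along an isogeny of degree prime to $p$. The Fourier transform of $\vartheta^{-p}$ is, up to shift, a simple bundle of slope $\vartheta/p$. Its pullback to $A$ is still simple. By [22], $E_0$ is semihomogeneous and is a twist of the closed fibre of this pullback. So $E_0$ has one deformation over the whole base.

The hull is a quotient of a power series ring in $n$ variables. Twisting our deformation maps this ring to the completed local ring of ${\rm Pic}^0$. The map is finite because $E_0$ has finite stabilizer. It is therefore flat and injective, which proves both claims. ∎

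We now quantize locally. Let $\mathcal F=\mathcal O_X[\tau]/(\tau^p)$. It is an $\mathcal O_{X'}$-algebra, with $\mathcal O_B$ acting as above and $p$-th powers of functions on $X$ acting as themselves. It is the pullback to $X'$ of the absolute Frobenius of $X$. On $U_i$, the form $d\eta_i$ is symplectic on $\mathcal F$ relative to $X'$.

THEOREM (Bezrukavnikov–Kaledin [5]; see also [7, §§1–2]). – *Let $W$ be the restricted Weyl algebra over $\bar{\mathbf F}_p[[h]]$, with $[x_a,y_a]=h$ and $x_a^p=y_a^p=0$.*

(1) *The algebra $\mathcal F$, with the class of $\eta_i$ modulo exact forms, is isomorphic to $W/h$ with its standard class, locally on $X'$ in the flat topology.*

(2) *The group scheme ${\rm Aut}\,W$ maps onto the automorphism group scheme of this pair. The kernel consists of the inner automorphisms.*

(3) *$W[1/h]$ is a matrix algebra. A lift $\tilde f$ of a function $f$ satisfies $\tilde f^p\equiv f^p+h^{p-1}f^{[p]}$ modulo $h^p$. Here $f^p$ is regarded as a scalar, and $f^{[p]}=\pm\big(\xi_f^{p-1}(\eta(\xi_f))-\eta(\xi_f^p)\big)$.*

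Give $W$ the anti-involution fixing $x_a,y_a$ and sending $h$ to $-h$. The kernel in (2) is pro-unipotent and $p$ is odd, so the automorphisms commuting with the anti-involution still surject. Their kernel is filtered by linear representations, which have no higher cohomology over an affine scheme.

We thus obtain quantizations $A_i$ of $(\mathcal F,\eta_i)$ on $U_i$, with anti-involutions. They are locally free of rank $p^{2n}$ over $\mathcal O_{X'}[[h]]$, and Azumaya after inverting $h$. Classical isomorphisms over affine open sets lift compatibly with the anti-involutions. Call an element *even* if the anti-involution fixes it. Even lifts exist, and they are unique modulo $h^2$.

Modulo $I^2$, the Hamiltonian field of $\tau_a$ is $\xi_a$. The formula for $\tau_a^{[p]}$ kills exact forms, so by Lemma 5 it is independent of $i$ modulo $I^2$. Hence
$$\tau^{[p]}\equiv C_0+C\tau\pmod{I^2}$$
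for a vector $C_0$ of functions on $B$. The linear term is identified by taking Hamiltonian fields. Put
$$h=\varepsilon^p,\qquad S=\mathcal O_B[[\varepsilon]][\gamma_1,\dots,\gamma_n]/(\gamma^p-C_0-\varepsilon^{p-1}C\gamma),\qquad S_0=S/\varepsilon .$$
The ring $S$ is a complete intersection, finite and flat over $\mathcal O_B[[\varepsilon]]$. Let $\mathcal O_{\mathfrak X}$ be the structure sheaf of the $\varepsilon$-adic completion of $X'\times_B{\rm Spec}\,S$.

LEMMA 8. – *On each $U_i$ there is a coherent $\mathcal O_{\mathfrak X}$-algebra $\mathcal A_i$, flat over $S$ and Azumaya after inverting $\varepsilon$, with $\mathcal A_i/\varepsilon=\mathcal D_{\mathcal O}\otimes S_0$. On overlaps these algebras are isomorphic, by isomorphisms which are the identity modulo $\varepsilon$. Every automorphism which is the identity modulo $\varepsilon$ is locally conjugation by an element of $1+\varepsilon\mathcal A_i$.*

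*Proof.* – Let $A$ be the base change of $A_i$ to $S$, and let $\hat\tau_a\in A_i$ be even lifts. Let $\mathcal A_i\subset A[1/\varepsilon]$ be generated by $A$ and the elements
$$z_a=(\hat\tau_a-\varepsilon^{p-1}\gamma_a)/h .$$
Since $[z_a,A]\subset A$, the module $\mathfrak L=A+\sum Az_a$ is an $A$-bimodule.

Let $f$ be an even lift of an element of $I^2$. We claim that
$$f/h\in\mathfrak L\cap\varepsilon\mathcal A_i.\tag{3}$$
Modulo $h^2$, the element $f$ is a sum of terms $\hat\tau_ag\hat\tau_{a'}$. Such a term, divided by $h$, equals $(\varepsilon^{-1}\gamma_a+z_a)g\hat\tau_{a'}$. The claim follows because $\hat\tau_{a'}\in A\cap\varepsilon^{p-1}\mathfrak L$.

Both $h^{-1}[\hat\tau_a,\hat\tau_{a'}]$ and the components of $h^{1-p}\hat\tau^p-C_0-C\hat\tau$ are even lifts of elements of $I^2$. By (3) and the equations of $S$, the elements $[z_a,z_{a'}]$ and the components of $z^p-Cz$ lie in $\mathfrak L\cap\varepsilon\mathcal A_i$.

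It follows that $\mathcal A_i$ is spanned over $A$ by the ordered monomials in $z$ with exponents less than $p$, so it is coherent. It also follows that there is a surjection $\mathcal D_{\mathcal O}\otimes S_0\to\mathcal A_i/\varepsilon$ sending $\xi_a$ to $z_a$. The source is torsion-free over $\mathcal O_{X'}$. Both sides have generic rank $p^{3n}$, because $\mathcal A_i$ has no $\varepsilon$-torsion and $\mathcal A_i[1/\varepsilon]=A[1/\varepsilon]$. So the map is an isomorphism, and flatness follows.

Next consider an overlap. Suppose two primitives agree modulo exact forms and $I^m$, with $m\ge2$. Write their difference as $\iota_vd\eta$, where $v$ has coefficients in $I^m$. In étale coordinates, $x\mapsto x+v(x)$ is an $\mathcal O_{X'}$-linear automorphism of $\mathcal F$, since elements of $I$ have zero $p$-th power. By Cartan's formula it improves the agreement to $I^{2m-1}$.

As $I$ is nilpotent, iteration gives an automorphism which matches the two classes and is the identity modulo $I^2$. Lift it to an isomorphism $A_i\cong A_{i'}$ respecting the anti-involutions. By (3), this induces $\mathcal A_i\cong\mathcal A_{i'}$, equal to the identity modulo $\varepsilon$.

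Finally let $\varphi$ be an automorphism over an affine open set, and work on the spectrum of its ring of functions, a complete intersection. There $\mathcal A_i$ is MCM, and it is Azumaya outside codimension three. The module
$$\mathcal N=\{g\in\mathcal A_i:\ \varphi(f)g=gf\text{ for all }f\}$$
satisfies Serre's condition $S_2$. On the Azumaya locus it is invertible and $\mathcal N\otimes\mathcal A_i\cong\mathcal A_i$. Taking determinants shows that it is torsion.

The punctured spectrum of a local complete intersection of dimension at least three has torsion-free Picard group [8, Thm. 7.2.1]. By noetherian induction, $\mathcal N$ is invertible everywhere. A local generator is a unit by Hartogs. If $\varphi$ is the identity modulo $\varepsilon$, this unit is scalar modulo $\varepsilon$, and we rescale it. ∎

LEMMA 9. – *The $\mathcal A_i$ can be glued to an algebra $\mathcal A$ deforming $\mathcal D_L\otimes S_0$, in such a way that the module $F_*L$ lifts to all orders over the strict henselization at each prime of $S_0$ of height at most one. Each ${\mathcal Hom}(F_*L,F_*\ell)$ lifts to a locally free right $\mathcal A$-module $\mathcal V_\ell$ of rank one.*

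*Proof.* – We may assume $L$ is trivial on the $U_i$. Compose the isomorphisms of Lemma 8 with conjugation by lifts of its transition functions. This gives $\mathcal D_L$ modulo $\varepsilon$. Suppose the gluing and the local lifts of $F_*L$ are given modulo $\varepsilon^m$.

By Lemma 8, the obstruction to gluing at the next order lies in $H^2(\mathcal D_L/\mathcal O_{X'})\otimes S_0$. By Lemma 6 there is an exact sequence
$$0\to H^2(\mathcal D_L)\to H^2(\mathcal D_L/\mathcal O_{X'})\to H^3(\mathcal O_{X'})$$
with free outer terms. So it suffices to check vanishing at the generic points of $S_0$. There our algebra is the endomorphism algebra of a deformation of $F_*L$, which lifts by Lemma 7. Choose any gluing at the next order.

At a prime of height at most one, the given module is locally projective by Lemma 6. Its lifts therefore exist locally and are locally isomorphic. The obstruction to a global lift lies in the base change of $H^2(\mathcal O_{X'})\otimes S_0$.

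At the generic points this obstruction does not depend on the module chosen at order $m$, because two choices differ by an element of ${\rm Pic}^0$, which is smooth. The obstructions thus define one rational section of the free module $H^2(\mathcal O_{X'})\otimes S_0$. It is regular in codimension one, hence regular, as $S_0$ is Cohen–Macaulay.

By Lemma 6, the map $H^1(\mathcal D_L/\mathcal O_{X'})\to H^2(\mathcal O_{X'})$ is onto. We can therefore change the gluing so as to cancel this section. This completes the induction.

The obstructions to lifting $\mathcal V_\ell$ lie in the free module $H^2(\mathcal D_\ell)\otimes S_0$. Generically, by Morita equivalence, they are the obstructions to deforming $F_*\ell$. They vanish by Lemma 7. ∎

*Proof of Theorem 2.* – Algebraize $\mathcal A$ and the $\mathcal V_\ell$, and pass to $S_1=S[1/\varepsilon]$. We obtain an Azumaya algebra on the base change of $X$ along $\mathcal O_B\to S_1$, $\varphi\mapsto\varphi^p$. It has the following properties.

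(i) *The modules $H^i({\mathcal End}_{\mathcal A}\mathcal V_\ell)$ are free of rank $\binom ni$, and $H^2(\mathcal O)\to H^2(\mathcal A)$ is zero.* At the generic points of $S_0$, Lemma 7 makes these endomorphism algebras constant deformations after flat base change. So the connecting maps of the $\varepsilon$-adic filtration vanish generically. They vanish everywhere by Lemma 6. The last claim is likewise checked generically.

(ii) *Over the strict henselization at each prime of height at most one, $\mathcal A$ is split by a bundle of slope $L/p$.* Such a prime specializes to a prime of $S_0$ of height at most one. Apply Lemma 9, Grothendieck's existence theorem and Artin approximation. Under this splitting, $\mathcal V_\ell$ corresponds to a bundle of slope $\ell/p$.

(iii) *The sheaf ${\mathcal End}_{\mathcal A}\mathcal V_\ell$ is balanced on the fibres over these primes.* This follows from Lemma 6 and the openness of semistability.

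(iv) *For $i\ge i_0$ and $\theta\in\Theta$, the bundle ${\mathcal Hom}_{\mathcal A}(\mathcal V_\ell,\mathcal V_{\ell L^i})\otimes\theta$ has no higher cohomology on any fibre.* Modulo $\varepsilon$ it is an iterated extension of copies of $F_*(L^i\otimes\theta^p)$.

(v) *The reduced norm of $\mathcal V_\ell$ is numerically equivalent to $(\ell L^{-1})^{p^{n-1}}$ on every fibre.* The reduced norm extends over $\varepsilon=0$ by Hartogs. There it sends a function $f$ on $X$ to $f^{p^n}$, so the two line bundles agree modulo $\varepsilon$. Numerical triviality is an open condition.

Next we lift to characteristic zero. Let $\tilde B$ be the lift of $B$ to the Witt vectors. Let $D$ be the $p$-adic completion of $\mathcal O(\tilde B)((\varepsilon))$. Lift $C_0$ and $C$, take two further sets $\zeta,\zeta'$ of $n$ variables, and put
$$S^\sharp=D[[\zeta,\zeta']][\gamma]/(\gamma^p-C_0-\varepsilon^{p-1}C\gamma-\zeta').$$
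This ring is regular. It is complete for the regular sequence $(p,\zeta,\zeta')$, with quotient $S_1$. Lift $\mathcal O_B\to S_1$ to $\mathcal O(\tilde B)\to S^\sharp$, using Frobenius on the Witt vectors and $t_a\mapsto t_a^p+\zeta_a$.

The induction of Lemma 9 now applies to the powers of $(p,\zeta,\zeta')$. We check its four inputs.

- An Azumaya algebra has local lifts, which are locally isomorphic and have only locally inner automorphisms.
- Property (i) replaces the cohomological part of Lemma 6, and $S_1$ is Cohen–Macaulay.
- Property (ii) supplies the locally projective modules in height at most one.
- Lemma 7 holds in mixed characteristic.

So $\mathcal A$ and the $\mathcal V_\ell$ lift to $X_{S^\sharp}$. On the geometric generic fibres, $\mathcal A$ is split by a bundle of slope $L/p$. The bundles corresponding to the $\mathcal V_\ell$ there are simple with $h^1({\mathcal End})\le n$, by semicontinuity, so they are semihomogeneous [22]. Properties (iii)–(v) persist by openness. For (iii), note that a divisor of the regular scheme ${\rm Spec}\,S^\sharp$ meets ${\rm Spec}\,S_1$ in codimension at most one.

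The ring $S^\sharp/(t^p+\zeta)$ is nonzero, regular and flat over $\mathbf Z_p$. The completion of $S^\sharp$ at a generic point of this quotient is therefore a power series ring in the images of the $t_a$. We can choose its coefficient field to contain the image of $O$. That field has characteristic zero and the cardinality of the continuum, so it embeds in $\mathbf C$ over $O$. We obtain a flat map $S^\sharp\to R$ over $B$, and we pull everything back to the original complex scheme $X_R$.

It remains to split $\mathcal A$. Let $Z_t$ be a very general fibre near $Z$. Take $p$ prime to $|\Theta|$, to the torsion of $H^3(Z,\mathbf Z)$, and to the torsion in the cokernels of
$$H^2(Z,\mathbf Z)\to H^2(Z_t,\mathbf Z)\qquad\text{and}\qquad H^2(Z,\mathbf Z)\to H^2(Z_t,\mathbf Z)/{\rm NS}(Z_t).$$
These conditions exclude only finitely many primes.

The class of $\mathcal A$ in $H^2(X_R,\mu_{p^n})=H^2(Z,\mathbf Z/p^n)$ then lifts to an integral class. Since $\mathcal A$ splits on the geometric generic fibre, the lift can be chosen with image in ${\rm NS}(Z_t)$. Its image in the locally free sheaf $R^2\pi_*\mathcal O$ then vanishes generically, hence vanishes. So it is the Chern class of a line bundle, and $\mathcal A={\mathcal End}\,E$ for a vector bundle $E$ on $X_R$.

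The slope of $E$ is $L/p+c'$ with $c'\in{\rm NS}(Z_t)$. The determinant shows that $p^nc'$ comes from $H^2(Z,\mathbf Z)$. So $c'$ does too, and it is the class of a line bundle. After twisting $E$ we have $c'=0$.

Put $E_\ell=\mathcal V_\ell\otimes_{\mathcal A}E$. These are vector bundles on all of $X_R$. They satisfy conditions 1 and 2 for fractional powers, with slope $\lambda(\ell)/p$. By (v), $\det E_{\ell'}\otimes\det E_\ell^{-1}$ is numerically equivalent to $(\ell'\ell^{-1})^{p^{n-1}}$.

Now let $V$ be a fractional power of slope $u/p$. Compare it with $E_{L^u}$ by Lemma 4(a), obtaining a line bundle $x$, and choose $\ell\in\Pi$ numerically equivalent to $L^u\otimes x$. Then $\det E_\ell$ and $\det V$ are numerically equivalent. Numerically trivial line bundles are $p$-th powers, so Lemma 4(a) gives $V\cong E_\ell\otimes N$ with $N$ numerically trivial. In particular $V$ is locally free.

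If $V'$ has slope $(u+i)/p$, the same argument gives $V'\cong E_{\ell L^i}\otimes N'$. Write $N'N^{-1}=\theta\otimes N_0$, with $\theta\in\Theta$ and $N_0\in G^\vee(R)$. Lemma 4(b) removes $N_0$. For $i\ge i_0$, property (iv) then shows that $R{\rm Hom}(V,V')$ is free in degree $0$. ∎
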